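\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ra}{\rightarrow}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\bV}{\mathbb V}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
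\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fX}{\mathfrak X}
\newcommand{\cg}{\check{\mathfrak g}}
\newcommand{\tg}{\widetilde{\mathfrak g}}
\newcommand{\sR}{\mathsf R}
\newcommand{\an}{\mathrm{an}}
\newcommand{\lalg}{\mathrm{lalg}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\dif}{\mathrm{dif}}
\newcommand{\Fil}{\mathrm{Fil}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GK}{GKdim}

\begin{document}

\title{Wall-crossing and Hodge filtrations for locally analytic\\ representations of $\GL_n(\Q_p)$}
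\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\rho$ be a generic $n$-dimensional de Rham representation of $\Gal_{\Q_p}$ with distinct Hodge--Tate weights, and let $\pi(\rho)$ be a locally analytic representation of $\GL_n(\Q_p)$ attached to $\rho$ by patching. We show that the dual of $\pi(\rho)$ is the image of a baby Verma module under an exact functor which commutes with wall-crossing. The Borel subalgebra defining this module is the Hodge filtration of $\rho$.
\end{abstract}
\tableofcontents

\section{Introduction and notation}

Let $n\geq 2$, let $p\nmid 2n$ be a prime, and put $G=\GL_n(\Q_p)$. Our coefficient field is a sufficiently large finite extension $E$ of $\Q_p$. Let $M_\infty$ be the patched module of \cite{CEG}, over the patched deformation ring $R_\infty$. An $E$-point $x$ of $R_\infty[1/p]$ gives a representation $\rho:\Gal_{\Q_p}\ra\GL_n(E)$. It also gives an admissible locally analytic representation $\pi(\rho)$ of $G$, the locally analytic vectors of the $x$-eigenspace in the Banach dual of $M_\infty$. When $x$ is global, this is a Hecke eigenspace in the completed cohomology of a definite unitary group.

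We assume throughout that $\rho$ is de Rham with Sen weights $k_1>\dots>k_n$, and that it is \emph{generic}: $D_{\mathrm{cris}}(\ad\rho(1))^{\varphi=1}=0$. There is no condition on the inertial type, on the slopes or on the reduction of $\rho$.

The $(\varphi,\Gamma)$-submodules of $D_{\mathrm{rig}}(\rho)[1/t]$ with these weights are parametrized by the flag variety $\cB$ of $D_{\dR}(\rho)$. The module $D_{\mathrm{rig}}(\rho)$ corresponds to the Hodge filtration $\Fil\in\cB(E)$. For $n=2$ and $\rho$ non-trianguline, Ding \cite{D1}, building on Colmez \cite{Co}, showed that the representations attached to the points of $\cB$ are quotients of one wall-crossing. They are all made of the same two pieces. The purpose of this paper is to find the corresponding structure on the whole of $\pi(\rho)$, for every $n$.

Let $\cg=\End_E(D_{\dR}(\rho))$ and let $\tg\ra\cg$ be the Grothendieck--Springer map, whose reduced fibre over $0$ is $\cB$. Let $\cE$ be the tilting bundle of Bezrukavnikov--Mirkovi\'c on $\tg$, and let $A_0$ be the fibre at $0\in\cg$ of $A=\End(\cE)$. The category $\Mod(A_0)$ of finite dimensional right $A_0$-modules is the characteristic zero form of the principal block of the restricted enveloping algebra of $\mathfrak{sl}_n$ in large characteristic (see \S~\ref{secbaby}). It has $n!$ simple objects, among them the trivial module $L_0$. It carries exact reflection functors $\sR_1,\dots,\sR_{n-1}$ and an exact functor $H^0$ of global sections. The skyscraper at $y\in\cB(E)$ gives a \emph{baby Verma module} $Z_y=\Hom(\cE,\cO_y)$.

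For representations of $G$, let $\Theta_i$ be the wall-crossing functor for the $i$-th simple root. Let $T$ be the translation to the most singular weight, and let $\Theta$ be $T$ followed by the translation back.

\begin{theorem}\label{main}
There is an exact $E$-linear functor $\Psi$ from $\Mod(A_0)$ to the category of duals of admissible locally analytic representations of $G$, with the following properties.

(1) $\Psi(Z_{\Fil})\cong\pi(\rho)^*$.

(2) There are isomorphisms, natural in $F\in\Mod(A_0)$,
\[
\Theta_i\Psi(F)\cong\Psi(\sR_iF),\qquad T\Psi(F)\cong H^0(F)\otimes_E T\pi(\rho)^*.
\]

(3) If $\pi(\rho)^{\lalg}\neq0$, then $\Psi$ is faithful and $(\Psi(F)^*)^{\lalg}\cong\Hom(F,L_0)\otimes_E\pi(\rho)^{\lalg}$.
\end{theorem}

Put $\pi(y)=\Psi(Z_y)^*$, so that $\pi(\Fil)=\pi(\rho)$. For a simple module $L$, put $\pi_L=\Psi(L)^*$, and let $m(L)$ be the multiplicity of $L$ in a baby Verma module.

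\begin{corollary}\label{cor}
Assume $\pi(\rho)^{\lalg}\neq0$.

(1) The $n!$ representations $\pi_L$ are non-zero, and $\pi_{L_0}=\pi(\rho)^{\lalg}$. Every $\pi(y)$, and in particular $\pi(\rho)$, has a filtration by closed subrepresentations whose graded pieces are the $\pi_L$, each taken $m(L)$ times.

(2) The $\pi(y)$, for $y\in\cB(E)$, are quotients of $\Theta\pi(\rho)$ by pairwise distinct subrepresentations. They satisfy $\pi(y)^{\lalg}\cong\pi(\rho)^{\lalg}$ and $T\pi(y)\cong T\pi(\rho)$. The wall-crossing $\Theta_i\pi(y)$ depends only on the partial flag obtained from $y$ by omitting the $i$-th step.
\end{corollary}

\begin{remark}
(1) The filtration has $2$, $9$ and $104$ steps for $n=2$, $3$ and $4$ (see \cite{Hu2}). For $n=3$ the piece $\pi(\rho)^{\lalg}$ occurs twice. Extra locally algebraic constituents were found for crystabelline $\rho$ in \cite{D3}. By the corollary they also exist in the supercuspidal case.

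(2) Ding conjectured that $T\pi(\rho)$ loses exactly the Hodge filtration. He also conjectured that the representations attached to the various filtrations are quotients of $\Theta\pi(\rho)$ \cite[Conj.~1.1, Conj.~1.5]{D2}. We construct such a quotient for every filtration, weakly admissible or not. We do \emph{not} prove that $\pi(y)$ is the eigenspace at another point of $R_\infty[1/p]$ with filtration $y$, or that $\Psi$ is independent of $x$. Nor do we claim that the $\pi_L$ are irreducible; this already fails for $n=2$ and crystabelline $\rho$.

(3) For $n\geq3$, the works \cite{Br,D3,BD} locate the Hodge filtration in explicit small subrepresentations of $\pi(\rho)$ for trianguline $\rho$, and \cite{Wa} studies translations of such subrepresentations. For $\GL_2(\Q_p)$, Wu \cite{Wu} expressed the translations of \cite{D1} through the Grothendieck--Springer map. On the finite slope part, Hellmann--Hernandez--Schraen \cite{HHS} compare patching functors with Bezrukavnikov's functor to sheaves on the Steinberg variety. These last two papers are the closest in spirit to Theorem~\ref{main}. For the relation with Breuil's $\Ext^1$ conjecture, see \S~\ref{seccomp}.
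\end{remark}

Here is an outline of the proof. Let $R$ be the completed local ring at $x$, and let $M$ be the deformation of $\pi(\rho)^*$ over $R$ given by $M_\infty$. Fontaine's operator is a matrix $\nu$ over $R$. Let $Y$ be the scheme of $\nu$-stable flags. Soergel's algebra $C$ acts on $\Theta M$ and on the global sections of any sheaf $\cF$ on $Y$, and we set
\[
\Phi(\cF)=\{z\in H^0(\cF)\otimes_R\Theta M\ |\ \text{the two actions of $C$ agree on $z$}\}.
\]
The main point is that $\Phi$ is exact on the sheaves which are filtered by structure sheaves of components of $Y$. The bundle $\cE|_Y$ is a summand of such a sheaf, and $\Psi$ is the tensor product with $\Phi(\cE|_Y)$.

As in the deformation method of \cite{So1,AJS}, exactness is checked in small codimension, here codimension two. This needs two $p$-adic inputs. The first is that $M$ and its twists by the Weyl group are flat over $R$. It comes from a dimension bound (Theorem~\ref{dim}), proved with the strategy used by Sorgdrager \cite{Sor} for $\GL_2$. The second is that a minor of $\nu$ kills the quotient of $M$ which is algebraic along a given root (Proposition~\ref{fitting}). It comes from the density of classical points.

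\subsection*{Notation}
Let $\cO_E$ be the ring of integers of $E$ and $\varpi$ a uniformizer. Put $K=1+pM_n(\Z_p)$ and $\Lambda=\cO_E[[K]][1/p]$. We write $D(K)=\varprojlim_r D_r$ for the distribution algebra, as in \cite{ST}. Let $\fg=\mathfrak{gl}_n(E)$ and $U=U(\fg)$, and let $\cZ$ be the centre of $U$. Put $d=n(n-1)/2$ and $g_0=n^2-d$.

\noindent Let $W=S_n$, with simple reflections $s_i$, identity $1$ and longest element $w_0$. A positive root is a pair $\beta=(i,j)$ with $i<j$. For the Bruhat order, $vs_\beta>v$ if and only if $v(i)<v(j)$.

\noindent The grade of a finitely generated module $N$ over a ring $B$ is the least $j$ with $\Ext^j_B(N,B)\neq0$. We write $N[\xi]$ for the kernel of $\xi$ on $N$.

\section{Translations of Hodge filtrations}

\subsection{Generalities}\label{secgen}
Let $(R,\fm)$ be the completed local ring of $R_\infty[1/p]$ at $x$. It is formally smooth over the framed deformation ring of $\rho$ (see \S~\ref{secpatch}). Apply Fontaine's theory \cite{Fo} to the Artinian quotients of $R$, as in \cite[\S~3.1, 3.2]{BHS2}. We obtain a free $R$-module $\mathbf D$ lifting $D_{\dR}(\rho)$, an endomorphism $\nu$, and a $\nu$-stable flag $\mathbf D=F_1\supset\dots\supset F_n\supset0$ lifting $\Fil$. Here $\mathbf D$ is the space of $\Gamma$-unipotent vectors in $D^+_{\dif}[1/t]$, the operator $\nu$ is induced by the connection $\nabla$, and $F_i=\mathbf D\cap t^{-k_i}D_{\dif}^+$. A deformation is de Rham exactly when $\nu$ vanishes on it.

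Let $h_i\in\fm$ be the eigenvalue of $\nu$ on $F_i/F_{i+1}$, so the Sen weights over $R$ are the $k_i+h_i$. Put $h_\beta=h_i-h_j$ for $\beta=(i,j)$. Fix a basis of $\mathbf D$ adapted to the flag. Then $\nu$ is a triangular matrix, and it defines a map $\Spec R\ra\cg$.

\begin{lemma}\label{smooth}
The ring $R$ is regular, and the $g_0$ entries of $\nu$ are part of a regular system of parameters.
\end{lemma}
\begin{proof}
Genericity gives $H^0(\ad\rho(1))=0$. Hence $H^2(\ad\rho)=0$ and $R$ is regular. The tangent vectors killing the entries of $\nu$ are those whose class lies in $H^1_g(\ad\rho)$. By Bloch--Kato duality this subspace has codimension $\dim H^1_e(\ad\rho(1))$. By genericity again, this number is $\dim D_{\dR}(\ad\rho(1))/\Fil^0=g_0$.
\end{proof}

Let $Y=\tg\times_{\cg}\Spec R$ be the scheme of $\nu$-stable decreasing flags. Let $h'_1,\dots,h'_n$ be the eigenvalues of $\nu$ on the graded pieces of the universal flag. By the lemma, $Y$ is obtained from the Steinberg variety by a regular base change. So the following facts hold (see \cite[\S~2.2, 2.3]{BHS2} and \cite[\S~2]{BR}).
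\begin{itemize}
\item The fibre product is Tor-independent and $Y$ is reduced.
\item The preimages of the Schubert cells are regular. Their closures are the irreducible components of $Y$. These are normal, and birational to $\Spec R$.
\item The locus where two different $h_\beta$ vanish has codimension two in $Y$.
\end{itemize}
For $v\in W$, let $Y_v$ be the component on which $h'_{v(i)}=h_i$ for all $i$, and let $\cO_v$ be its structure sheaf. Thus $Y_1\cong\Spec R$ is the section given by $F_\bullet$.

We will use the following local description. Let $\fp$ be a prime of $R$ which contains $h_\beta$ for exactly one root $\beta=(i,j)$. Then $\mathbf D_\fp$ is the direct sum of $n-2$ eigenlines and a $\nu$-stable plane. The plane has a basis $u,w$ with
\[
\nu u=h_iu+ew,\qquad \nu w=h_jw,\qquad\text{for some } e\in R_\fp.
\]
So $Y_\fp$ is the disjoint union of the schemes $(Y_v\cup Y_{vs_\beta})_\fp$ for $v(i)<v(j)$. Each is the scheme of $\nu$-stable rank one quotients $\cO(1)$ of the plane. In the coordinates $(u:w)$ on $\bP^1_{R_\fp}$,
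\begin{equation}\label{local}
Y_v\cup Y_{vs_\beta}=\{w(h_\beta u+ew)=0\},\qquad Y_v=\{w=0\}.
\end{equation}
Put $\xi=h'_{v(i)}-h_i$ and $\eta=h'_{v(i)}-h_j$. On this scheme we have
\begin{equation}\label{local2}
\xi\eta=0,\quad H^0(\cO)=R_\fp\oplus R_\fp\xi,\quad H^0(\cO(1))=R_\fp u\oplus R_\fp w,\quad \xi u=ew,\quad \eta w=0.
\end{equation}

\subsection{Reflection functors}
For $1\leq i<n$, let $\pi_i:\tg\ra\tg_i$ be the map which forgets the $i$-th step of the flag. The derived functor $\sR_i=\pi_i^*\pi_{i*}$ is self-adjoint. By the projection formula,
\begin{equation}\label{VR}
R\Gamma(\sR_i\cF)\cong E[h']\otimes_{E[h']^{s_i}}R\Gamma(\cF).
\end{equation}
By \cite[\S~1, 2]{BR}, the extended affine braid group acts on $D^b\mathrm{Coh}(\tg)$. For $v\in W$, the kernel of $T_v$ is the structure sheaf of the closure of the graph of $v$. The lattice acts by line bundles. Write $T_i=T_{s_i}$. Then $\sR_iT_i\cong\sR_i$, and there are distinguished triangles \cite[\S~2.3]{BM}
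\begin{equation}\label{tri}
\mathrm{id}\ra\sR_i\ra T_i,\qquad T_i^{-1}\ra\sR_i\ra\mathrm{id}.
\end{equation}
Let $\theta_1,\dots,\theta_n$ be the twists by the tautological line bundles or by their inverses, the sign being such that $\theta_i=T_i\theta_{i+1}T_i$. Put
\[
\omega=\theta_1T_1^{-1}\cdots T_{n-1}^{-1},\qquad \sR_0=\omega\sR_{n-1}\omega^{-1}.
\]

We recall \cite[Thm.~1.5.1, \S~2.3--2.5]{BM}. There is an $\SL_n$-equivariant vector bundle $\cE$ on $\tg$ with the following properties.
\begin{itemize}
\item It is a finite direct sum of objects $\sR_{i_1}\cdots\sR_{i_m}\cO$ with $i_a\in\Z/n$, and $\cO$ is one of them.
\item It has no higher self-extensions, and $\RHom(\cE,-)$ is a derived equivalence with right modules over $A=\End(\cE)$.
\item The functors $\sR_i$, $i\in\Z/n$, are exact on $A$-modules. Being self-adjoint, they preserve projectives.
\end{itemize}
There are two conventions for the affine reflection, and Grothendieck duality exchanges them. We replace the bundle of \cite{BM} by its dual if necessary.

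The relative dualizing complex of $\tg\ra\cg$ is trivial, so $\RHom_{\cO(\cg)}(A,\cO(\cg))\cong A$. Hence $A$ is projective over $\cO(\cg)$ and $A_0$ is self-injective. The functors and relations above pass to the Tor-independent base change $Y$ \cite[\S~4]{BR}. The pullback $\cE_Y$ is a tilting generator on $Y$, with endomorphism ring $A_R=A\otimes_{\cO(\cg)}R$. We call a sheaf on $Y$ \emph{projective} if it is a summand of some $\cE_Y^{\oplus m}$.

\subsection{Standard sheaves}
Let $\cS$ be the class of coherent sheaves on $Y$ which have a finite filtration with graded pieces among the $\cO_v$.

\begin{proposition}\label{std}
(1) The class $\cS$ is stable under $\sR_i$ for all $i\in\Z/n$.

(2) The sheaf $\cO_Y$ has a filtration in which each $\cO_v$ occurs once, with $\cO_1$ as subobject and $\cO_{w_0}$ as quotient. Moreover $H^0(\cO_Y)=E[h']\otimes_{E[h']^W}R$.

(3) For $\cF\in\cS$, the complexes $R\Gamma(\cF)$ and $\RHom(\cE_Y,\cF)$ are free $R$-modules in degree $0$.

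(4) Every $\cF\in\cS$ is a quotient of a projective sheaf in $\cS$, with kernel in $\cS$.

(5) For a line bundle $\cL$ on $\cB$, the sheaf $\cO_v\otimes\cL$ lies in the triangulated subcategory of $D^b\mathrm{Coh}(Y)$ generated by $\cS$.
\end{proposition}
\begin{proof}
(1) The description of the kernels gives $\cO_v=T_v\cO_1$. The braid relations give $\omega T_i=T_{i+1}\omega$ for $i\leq n-2$, and
\[
\omega T_{n-1}\cdots T_j=T_1\cdots T_{j-1}\theta_j\qquad(1\leq j\leq n).
\]
Every $v$ is a reduced product $v's_{n-1}\cdots s_j$ with $v'\in\langle s_1,\dots,s_{n-2}\rangle$. Hence $\omega T_v=T_{cv}\theta_j$, where $c=s_1\cdots s_{n-1}$. Line bundles on $Y_1$ are trivial, so $\omega\cO_v\cong\cO_{cv}$.

Represent $v$ by the word $(v^{-1}(1),\dots,v^{-1}(n))$, with positions taken modulo $n$. Then $c$ rotates the word. Suppose that the letter in position $i\in\Z/n$ is smaller than the next one, and let $v'$ be obtained by exchanging these two letters. Then we have
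\begin{equation}\label{move}
0\ra\cO_v\ra\sR_i\cO_v\ra\cO_{v'}\ra0,\qquad \sR_i\cO_{v'}\cong\sR_i\cO_v.
\end{equation}
For $i\neq0$ this is (\ref{tri}). For $i=0$ it follows by conjugating with $\omega$. This proves (1).

(5) By the above and (\ref{tri}), the subcategory generated by $\cS$ is stable under $T_i^{\pm1}$ and $\omega^{\pm1}$. So it is stable under all the $\theta_j^{\pm1}$.

(2) Refine the Bruhat order to a total order. Let $J_v$ be the ideal of functions vanishing on the components which come after $Y_v$. As $Y$ is reduced, this is a filtration of $\cO_Y$, and its graded piece at $v$ is an ideal $I_v\subset\cO_v$. We claim that $I_v$ is generated by $\delta_v=\prod_{vs_\beta>v}h_\beta$.

The equivariant class of the Schubert variety of $v$ is a polynomial in $h$ and $h'$. It vanishes on $Y_{v'}$ for $v'\not\leq v$, and equals $\pm\delta_v$ on $Y_v$. So $\delta_v\in I_v$. Conversely, let $vs_\beta>v$, and take a prime divisor of $Y_v$ on which $h_\beta$ vanishes. No other root vanishes on it. By (\ref{local}), the intersection $Y_v\cap Y_{vs_\beta}$ is defined there by $h_\beta$. So local sections of $I_v$ are divisible by $\delta_v$ in codimension one, hence everywhere, because $Y_v$ is normal. This proves the claim. Since $H^0(\cO_v)=R$, the Schubert classes form a basis of $H^0(\cO_Y)$, which gives the last assertion.

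(3) By (\ref{VR}), (\ref{move}) and induction on the length of $v$, the sheaf $\cO_v$ has no higher cohomology. This gives the claim for $R\Gamma$. The other claim follows from (1) and the self-adjointness of the $\sR_i$.

(4) By (3) and the horseshoe lemma, it suffices to treat the $\cO_v$. The case $v=w_0$ follows from (2). If $\cP\ra\cO_v$ has the required properties, then so has the composite $\sR_i\cP\ra\sR_i\cO_v\ra\cO_{v'}$ from (\ref{move}). It remains to see that the moves $v\mapsto v'$ lead from any word to any other. A move takes a letter one step to the right past a larger letter. The letter $1$ can always move, and $n-1$ of its moves rotate the word. By induction on the number of letters, moving $1$ out of the way when necessary, we can put $2,\dots,n$ in any cyclic order. We then place $1$ and rotate.
\end{proof}

Put $Z_R(v)=\Hom(\cE_Y,\cO_v)$. Note that $Z_R(1)/\fm=Z_{\Fil}$.

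\begin{proposition}\label{criterion}
Let $Q$ be a left $A_R$-module, not necessarily finitely generated. Assume that for every $v$ the complex $Z_R(v)\otimes^L_{A_R}Q$ is a flat $R$-module in degree $0$. Then $-\otimes_{A_R}Q$ is exact on modules of finite length.
\end{proposition}
\begin{proof}
We first show that $F\otimes^L_{A_R}Q$ is bounded for every finitely generated $F$. Let $\cN=\cE_Y^\vee\otimes^L_{A_R}Q$. This is a quasi-coherent complex on $Y$, bounded above, and
\[
\RHom(\cE_Y,\cF)\otimes^L_{A_R}Q\cong R\Gamma(\cF\otimes^L\cN).
\]
By the hypothesis and Proposition~\ref{std} (5), $R\Gamma(\cL\otimes\cO_v\otimes^L\cN)$ is bounded for every $\cL$. Embed $Y$ in a projective space over $R$ and use Beilinson's resolution of the diagonal. We find that $\cO_v\otimes^L\cN$ is bounded.

Every point $z$ of the scheme $Y$ is a regular point of some $Y_v$. So there is a constant $b$ such that $k(z)\otimes^L\cN$ has no cohomology in degrees $<-b$, for all $z$. The same then holds for $\cF\otimes^L\cN$ for all coherent $\cF$, by Noetherian induction. Indeed, let $B$ be the ring of an integral closed subscheme of an affine open, and let $i<-b$. Every non-zero $f\in B$ is injective on $H^i(B\otimes^L\cN)$, by the induction hypothesis for $B/f$. This module vanishes at the generic point, so it is zero. The first claim follows.

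By hypothesis $\Tor_i(Z_R(v)/\fm,Q)=0$ for $i>0$. As $A_0$ is self-injective, a simple module $L$ embeds in $A_0$. By Proposition~\ref{std}, $A_0$ is a summand of a module filtered by the $Z_R(v)/\fm$. So there is an exact sequence $0\ra L\ra Z_R(v)/\fm\ra F\ra0$ for some $v$. It gives $\Tor_i(L,Q)\cong\Tor_{i+1}(F,Q)$ for $i>0$. There are finitely many simple modules, so descending induction on $i$ gives $\Tor_i(L,Q)=0$ for all $L$ and all $i>0$.
\end{proof}

\subsection{A digression on baby Verma modules}\label{secbaby}
The algebra $A_0$ and the functors $\sR_i$ are defined over a localization of $\Z$. Let $\ell$ be a large prime. Over $\overline{\mathbb F}_\ell$, the category of $A_0$-modules is equivalent to the principal block of restricted $\mathfrak{sl}_n$-modules \cite[Thm.~1.6.7]{BM}. The $Z_y$ correspond to baby Verma modules \cite[\S~3.1]{BMR1}. The functors $\sR_1,\dots,\sR_{n-1}$ correspond to the wall-crossing functors for the finite simple reflections \cite[\S~2.2]{BMR2}. Replacing $\cE$ by its dual does not affect these statements, since the dual of a baby Verma module is again one.

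We take $E$ large enough to split $A_0$. For $\ell\gg0$, spreading out identifies the simple modules in the two characteristics. It also identifies the multiplicities in $Z_y$ and in $\sR_iL$, the head of $Z_y$, and the dimensions of $\Ext^1$ between simple modules. In particular $Z_y$ has simple head, and $\Ext^1_{A_0}(L_0,L_0)=0$.

\begin{lemma}\label{climb}
For every simple module $L$, the module $L_0$ is a constituent of some $\sR_{i_1}\cdots\sR_{i_m}L$ with $m\geq0$ and $1\leq i_a<n$. It is the only simple module killed by $\sR_1,\dots,\sR_{n-1}$.
\end{lemma}
\begin{proof}
We work in characteristic $\ell$. The module $L$ is the restriction of a simple $\SL_n$-module $L(w\cdot0+\ell\gamma)$, with $w\in W$ and $\gamma$ a weight. Consider any dominant weight of this form. Crossing the wall $s$ kills $L(w\cdot0+\ell\gamma)$ if $ws>w$. If $ws<w$, it produces a module with the constituent $L(ws\cdot0+\ell\gamma)$ \cite[II.7]{Ja}. After finitely many steps we reach $L(\ell\gamma)$, on which $\mathfrak{sl}_n$ acts trivially. Both assertions follow.
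\end{proof}

\section{Locally analytic representations of $\GL_n(\Q_p)$}

\subsection{A dimension bound}
For a matrix $X$ in characteristic $p$, let $X^{(p)}$ be obtained by raising its entries to the $p$-th power. The next lemma concerns the nilpotent bicone of \cite{CM}. Its proof adapts the isotropy argument for the global nilpotent cone \cite{Gi}.

\begin{lemma}\label{pencil}
Let $k=\overline{\mathbb F}_p$ and $c\in k^\times$. Let $\Sigma\subset M_n(k)$ be an irreducible subvariety such that $X+zX^{(p)}$ is nilpotent for all $X\in\Sigma$ and $z\in k$. Let $\mathbf O$ be the conjugacy class of $X+cX^{(p)}$ for generic $X\in\Sigma$. Then $\dim\Sigma\leq\frac12\dim\mathbf O$.
\end{lemma}
\begin{proof}
Let $L/k$ be a finitely generated field and let $X\in M_n(L)$ be nilpotent. Choose $g\in\GL_n(L)$ with $g^{-1}Xg$ strictly upper triangular, and put
\[
\vartheta(X)=\tr(X\,dg\,g^{-1})\in\Omega_{L/k}.
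\]
This does not change if $g$ is multiplied on the right by an upper triangular matrix or by a constant matrix. By the Bruhat decomposition it is independent of $g$. Taking $g^{-1}Xg$ in Jordan form, we see that $d\vartheta(X)$ is, up to sign, the pullback of the Kirillov--Kostant form on the class of $X$. For $\GL_n$ this form is symplectic in every characteristic.

Suppose that $X+zX'$ is nilpotent for an indeterminate $z$. Choose a flag over $L(z)$ which makes it strictly triangular, and extend it to a flag of subbundles on $\bP^1_L$. Take local frames $g$ adapted to this flag, and set $dz=0$. The expressions $\tr((X+zX')\,dg\,g^{-1})$ glue to an $\Omega_{L/k}$-valued function on $\bP^1_L$. It is regular on the affine line and has at most a simple pole at infinity. So it has degree at most one in $z$, and therefore
\begin{equation}\label{additive}
\vartheta(X+X')=\vartheta(X)+\vartheta(X').
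\end{equation}

Let $\mathbf O'$ be the class of a generic $X\in\Sigma$. It is also the class of $cX^{(p)}$. Consider the rational map
\[
\GL_n\times\Sigma\dashrightarrow\mathbf O'\times\mathbf O'\times\mathbf O,\qquad(\gamma,X)\mapsto\gamma\,\big(X,\ cX^{(p)},\ X+cX^{(p)}\big)\,\gamma^{-1}.
\]
Reverse the sign of the symplectic form on the last factor. By (\ref{additive}), the image of the differential at the generic point is isotropic. So its rank is at most $\dim\mathbf O'+\frac12\dim\mathbf O$. On the other hand, the second component of the differential is surjective. The vectors tangent to $\Sigma$ are killed by this component, because $d(X^{(p)})=0$, and they inject under the first. So the rank is at least $\dim\mathbf O'+\dim\Sigma$.
\end{proof}

Put $r_m=p^{-1/(p^m(p-1))}$.

\begin{theorem}\label{dim}
Let $N$ be a finitely generated $\Lambda$-module such that $D(K)\otimes_\Lambda N$ is killed by an ideal of finite codimension in $\cZ$. Let $N'$ be a coadmissible subquotient of $D(K)\otimes_\Lambda N$, with annihilator $I$ in $U$. Then for $m\gg0$ the $D_{r_m}$-module $D_{r_m}\otimes N'$ has grade at least $n^2-\frac12\GK(U/I)$. In particular, $N$ has grade at least $g_0$.
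\end{theorem}
\begin{proof}
Let $b_{ij}=\exp(pE_{ij})-1\in\cO_E[[K]]$. For $1/p<r<1$, the ring $\gr D_r$ is the commutative polynomial ring in the symbols of the $b_{ij}$ over $\gr E$ \cite[\S~4]{ST}. Note that $\Spec\gr E=\mathbb G_m$. The grade of a finitely generated $D_r$-module is the codimension of the support of its graded module \cite[\S~8]{ST}.

We first show that for $r$ close to $1$ the support of $\gr(D_r\otimes N)$ has the form $\Sigma_0\times\mathbb G_m$ (compare \cite[Lem.~4.8]{ST} and \cite{Sor}). Write $N=(\cO_E[[K]]^a/J)[1/p]$ with $J$ saturated. Choose $u_1,\dots,u_s\in J$ such that the symbols of their reductions generate $\gr(J/\varpi)$, for the filtration induced by the degree in the $b_{ij}$. For $r$ close to $1$, the symbol of $u_i$ for $\|\cdot\|_r$ is that of its reduction $\bar u_i$.

Let $u\in J$. Write $\bar u=\sum\bar a_i\bar u_i$ with $\deg\bar a_i+\deg\bar u_i\geq\deg\bar u$, and lift the $\bar a_i$ with Teichm\"uller coefficients. Then $u=\sum a_iu_i+\varpi u'$ with $u'\in J$, and every term has norm at most $\|u\|_r$. Iterating, we see that the symbols of the $u_i$ generate $\gr(D_rJ)$. They do not involve the variable of $\gr E$, which proves the claim.

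Now take $r=r_m$. The series $pE_{ij}=\log(1+b_{ij})$ has exactly two dominant terms, of degrees $p^m$ and $p^{m+1}$. Its norm tends to infinity with $m$. Let $X$ be the matrix of the symbols of the $b_{ij}^{p^m}$, and let $c$ be the symbol of $1/p$. The matrix of the symbols of the $pE_{ij}$ is then $c^m(X+cX^{(p)})$.

The associated variety of $U/I$ is a union of closures of nilpotent classes. So it is cut out by finitely many homogeneous polynomials $f$ over $\Z$, namely products of minors of powers of the generic matrix. The same polynomials cut out the corresponding classes in characteristic $p$. Some power $f^a$ is the principal symbol of an element of $I$. If $f\not\equiv0\bmod p$ and $m\gg0$, the symbol of this element in $\gr D_{r_m}$ is $f(X+cX^{(p)})^a$, up to a unit. So on the support of $\gr(D_{r_m}\otimes N')$, the matrix $X+cX^{(p)}$ lies in a nilpotent class of dimension at most $\GK(U/I)$.

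Apply this to $D(K)\otimes N$ itself. As its support is a product, $X+zX^{(p)}$ is nilpotent on $\Sigma_0$ for all $z$. The support attached to $N'$ lies in $\Sigma_0\times\mathbb G_m$. By Lemma~\ref{pencil}, its fibres over $\mathbb G_m$ have dimension at most $\frac12\GK(U/I)$. The last assertion follows, because $D(K)$ is faithfully flat over $\Lambda$ \cite[Thm.~5.2]{ST}.
\end{proof}

The rings $\Lambda$ and $D_r$, and their analogues for $K\times\Z_p^q$, are Auslander regular \cite{Ve}, \cite[\S~8]{ST}. We use the following standard acyclicity lemma.

\begin{lemma}\label{acyclic}
Over an Auslander regular ring $B$, let $P^\bullet$ be a bounded complex of finitely generated projective modules in degrees $\geq-a$. If all its cohomology modules have grade $\geq b$, then $H^i(P^\bullet)=0$ for $i<b-a$.
\end{lemma}
\begin{proof}
The dual complex lies in degrees $\leq a$. By the Auslander condition its cohomology modules have grade $\geq b$. Apply $\RHom_B(-,B)$ once more.
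\end{proof}

\subsection{The patched module}\label{secpatch}
Let $R_p$ be the framed deformation ring of the reduction of $\rho$. Let $\fX$ and $\fX_p$ be the rigid generic fibres of $R_\infty$ and $R_p$, and let $\Pi_\infty$ be the Banach dual of $M_\infty$. For $\kappa\in\Z^n$ with distinct entries, let $V_\kappa^*$ be the irreducible algebraic representation attached to the Sen weights $\kappa$. We normalize the Harish-Chandra isomorphism $\cZ\cong E[\kappa_1,\dots,\kappa_n]^W$ so that $\cZ$ acts on $V_\kappa$ through the point $\kappa$. We choose the Borel subalgebra for which decreasing tuples are dominant. Only the following properties of $M_\infty$ are used.

\begin{itemize}
\item[(P1)] The ring $R_\infty$ is an algebra over $S_\infty=\cO_E[[\Z_p^q]]$, and $M_\infty$ is an $R_\infty[G]$-module which is finite free over $S_\infty[[K]]$ \cite[Prop.~2.10]{CEG}. The space $\fX$ is the product of $\fX_p$ with a smooth space. It is equidimensional of dimension $q+g_0$, by \cite{BIP}.
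\item[(P2)] For $K'\subset K$ open, $R_p$ acts on $\Hom_{K'}(V_\kappa^*,\Pi_\infty)$ through a reduced quotient whose characteristic zero points are de Rham with Sen weights $\kappa$. This is \cite[Lem.~4.17]{CEG}, whose proof applies to any level.
\item[(P3)] Put $\fD=D(K\times\Z_p^q)$ and $M^{\an}=\fD\otimes_{S_\infty[[K]]}M_\infty$. This is an $\cO(\fX)$-module \cite[\S~3.1]{BHS1}. The centre $\cZ$ acts on it through the map $\cZ\ra\cO(\fX)$ given by the Sen polynomial \cite{DPS}.
\end{itemize}

Put $M=\varprojlim_aM^{\an}/\fm_x^a$ and $\overline M=M^{\an}/\fm_x=\pi(\rho)^*$. Each $M^{\an}/\fm_x^a$ is the dual of the admissible representation $\Pi_\infty[\fm_x^a]^{\an}$.

\begin{proposition}\label{flat}
The $R$-module $M$ is flat and $\fm$-adically complete, with $M/\fm=\overline M$. The $\Lambda$-module $M_\infty[1/p]/\fm_x$ has projective dimension at most $g_0$.
\end{proposition}
\begin{proof}
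Let $g=q+g_0$. By prime avoidance, choose $f_1,\dots,f_g\in R_\infty[1/p]$ which form a regular system of parameters at $x$ and generate an ideal of finite codimension. The Koszul homology modules $H_i(f;M_\infty[1/p])$ are finitely generated over $\Lambda$. By (P3) they satisfy the hypothesis of Theorem~\ref{dim}. So they have grade $\geq g_0$ over $\Lambda$, and hence grade $\geq g$ over $S_\infty[[K]][1/p]$.

By Lemma~\ref{acyclic}, the Koszul complex is a free resolution of $M_\infty[1/p]/(f)$. Its summand $M_\infty[1/p]/\fm_x$ thus has projective dimension at most $g$ over $S_\infty[[K]][1/p]$, hence at most $g_0$ over $\Lambda$. Moreover $M_\infty[1/p]/\fm_x^a$ is flat over $R/\fm^a$ for all $a$. This remains true after the flat base change $\Lambda\ra D(K)$. The first assertion follows by passing to the limit.
\end{proof}

We record the structure of $\fD$ over $U$. Let $\widehat U_m$ be the $p$-adic completion of the enveloping algebra of $p^m\mathfrak{gl}_n(\cO_E)$, with $p$ inverted. It is flat over $U$. For $r=p^{-1/p^m}$, the ring $D_r$ is finite free over $\widehat U_m$, with a basis of group elements \cite[\S~10]{AW}. Write $D(\Z_p^q)=\varprojlim B_m$ with $B_m$ affinoid. For a finitely generated right $U$-module $X$, the right $\fD$-module $X\otimes_U\fD$ is coadmissible. So, with this value of $r$,
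\begin{equation}\label{levels}
X\otimes_U\fD=\varprojlim_m\big((X\otimes_U\widehat U_m)\otimes_{\widehat U_m}D_r\big)\widehat\otimes_EB_m.
\end{equation}
In particular $\fD$ and $M^{\an}$ are flat over $U$.

\subsection{Translations}
Let $S$ be the Henselization of $E[\kappa]$ at $(k_1,\dots,k_n)$, and write $h_i=\kappa_i-k_i$. It is ind-\'etale over $\cZ$, and it maps to $R$ compatibly with the notation of \S~\ref{secgen}. By (P3), $M$ is a module over $U_S=U\otimes_\cZ S$.

Let $\cH$ be the category of $U_S$-bimodules which are finitely generated as right modules and whose adjoint action is algebraic. We write $h_i$ for the right action of $h_i$, and $h_i'$ for its left action. The functors $\Theta_i$ and $\Theta$ are given by objects of $\cH$, denoted by the same letters. We recall the following from \cite{BG,So1,So2,Fi}.

\begin{itemize}
\item[(O1)] Tensoring with the deformed dominant Verma module identifies $\cH$ with a regular block of the deformed category $\cO$ over $S$. Every object has a finite projective resolution. The projectives are the summands of the bimodules $V\otimes_EU_S$, with $V$ algebraic, which lie in this block. They are stable under tensor products and under duality on either side.
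\item[(O2)] Let $\Delta_v\in\cH$ be the Verma object on which $h'_{v(i)}=h_i$, so $\Delta_1=U_S$. For $s_iv>v$ we have $\Theta_i\Delta_v\cong\Theta_i\Delta_{s_iv}$ and an exact sequence $0\ra\Delta_v\ra\Theta_i\Delta_v\ra\Delta_{s_iv}\ra0$.
\item[(O3)] The object $\Theta$ is projective, with a Verma flag in which each $\Delta_v$ occurs once. We have $\End(\Theta)=C:=E[h']\otimes_{E[h']^W}S$. The functor $\bV=\Hom(\Theta,-)$ is fully faithful on objects with a Verma flag. It sends $\Delta_v$ to $S_v=C/(h'_{v(i)}-h_i)_i$, and $\bV\Theta_i\cong E[h']\otimes_{E[h']^{s_i}}\bV$.
\end{itemize}
For projective $P$ we get $\Hom(P,\Hom_C(S_v,\Theta))=\Hom_C(\bV P,\Hom_C(S_v,C))\cong\Hom(P,\Delta_v)$. Hence
\begin{equation}\label{verma}
\Hom_C(S_v,\Theta)\cong\Delta_v.
\end{equation}

For $X\in\cH$ we write $X\otimes M$ for $X\otimes_{U_S}M$. The module $V\otimes_EM$ carries the diagonal action of $D(G)$, as in \cite{JLS}. Morphisms between the bimodules $V\otimes_EU_S$ induce continuous $G$-equivariant maps modulo each power of $\fm$. So $X\otimes M$ is an $R\otimes_ED(G)$-module, functorially in $X$, and $(X\otimes M)/\fm$ is coadmissible.

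\begin{lemma}\label{exact}
The functor $X\mapsto X\otimes M$ is exact on $\cH$. For a Harish-Chandra bimodule $X$ over $U$, the module $X\otimes_UM$ is the $\fm_x$-adic completion of $X\otimes_UM^{\an}$.
\end{lemma}
\begin{proof}
Completion is exact on coadmissible $\fD$-modules $N=\varprojlim N_r$ with a commuting action of $R_\infty$. Indeed, it is exact on the $N_r$ by the Artin--Rees lemma for central ideals. As each $N/\fm_x^a$ is coadmissible, we also have $R\varprojlim_r\widehat{N_r}=R\varprojlim_aN/\fm_x^a=\widehat N$.

A Harish-Chandra bimodule $X$ has a presentation by bimodules $V\otimes_EU$. This gives the second assertion. As $M^{\an}$ is flat over $U$, the functor $-\otimes_UM$ is then exact on Harish-Chandra bimodules. So it is exact on $\cH$, whose objects are unions of such bimodules. Finally $X\otimes M=(X\otimes_UM)\otimes_{S\otimes_\cZ S}S$, and $S$ is flat over $S\otimes_\cZ S$.
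\end{proof}

\begin{proposition}\label{flatv}
For every $v\in W$, the module $M_v=\Delta_v\otimes M$ is flat over $R$.
\end{proposition}
\begin{proof}
For $s_iv>v$, the module $M_v$ is the kernel of a surjection $\Theta_iM_{s_iv}\ra M_{s_iv}$. So it suffices to treat $v=w_0$. Let $P_\bullet$ be a finite projective resolution of $\Delta_{w_0}$. The terms of $P_\bullet\otimes M$ are flat and complete. So it suffices to show that $P_\bullet\otimes\overline M$ is exact in negative cohomological degrees.

For $w\in W$, let $L_w\in\cH$ correspond to the simple module of highest weight $w\cdot\lambda$, where $\lambda$ is the dominant weight of the block. Let $\Theta_w$ be its projective cover. Put $a_w=\mathbf a(w_0w)$, where $\mathbf a$ is Lusztig's function. We use two known facts. First, the quotient of $U$ by the left or the right annihilator of $L_w$ has Gelfand--Kirillov dimension $2(d-a_w)$ (see \cite{Lu}). Second, the tilting module obtained by applying $\Theta_w$ to the simple Verma module has projective dimension $a_w$ in category $\cO$ \cite{Ma}. By Nakayama's lemma, the same holds for its flat deformation $\Theta_w\Delta_{w_0}$.

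We claim that
\begin{equation}\label{depth}
\Ext^i_{U_S}(L_w,\overline M)=0\quad\text{for } i<a_w.
\end{equation}
Resolve $L_w$ by projectives of $\cH$. These groups are then computed by a complex in degrees $\geq0$ whose terms are summands of modules $V\otimes_E\overline M$. After base change to $D_{r_m}$, the terms have projective dimension at most $g_0$, by Proposition~\ref{flat}. The cohomology is killed by the right annihilator of $L_w$. By Theorem~\ref{dim} it has grade at least $g_0+a_w$ for $m\gg0$. Lemma~\ref{acyclic} gives (\ref{depth}).

Let $X^\bullet$ be the complex of duals of the $P_j$, so that $\Hom_{U_S}(X^\bullet,\overline M)=P_\bullet\otimes\overline M$. We have
\[
\Hom_\cH(\Theta_w,H^j(X^\bullet))=H^j\Hom_\cH(\Theta_wP_\bullet,\Delta_1)=\Ext^j_\cH(\Theta_w\Delta_{w_0},\Delta_1),
\]
and this vanishes for $j>a_w$. Let $\overline X^\bullet$ be the homological Koszul complex of $h'_1,\dots,h'_n$ on $X^\bullet$. Its cohomology has finite length, and $L_w$ occurs in it only in degrees $j\leq a_w$. By (\ref{depth}), $\Hom_{U_S}(\overline X^\bullet,\overline M)$ has no cohomology in negative degrees. Since the $h_i$ kill $\overline M$, this complex contains $P_\bullet\otimes\overline M$ as a direct summand.
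\end{proof}

\subsection{Fontaine's operator and the walls}
Fix $\beta=(i,j)$. Over $S/h_\beta$, the Shapovalov element gives a map of Verma objects $\Delta_{s_\beta}/h_\beta\ra\Delta_1/h_\beta$ which is injective on every fibre \cite[\S~4.12]{Hu1}. Let $Q_\beta\in\cH$ be its cokernel. It is a quotient of $U_S$, flat over $S/h_\beta$.

\begin{proposition}\label{fitting}
The minors of size $n-i$ of the endomorphism $\nu-h_i$ of $F_i$ kill $Q_\beta\otimes M$.
\end{proposition}

Note that $F_i$ has rank $n-i+1$. For the proof we need a density statement. Let $H$ be the hyperplane $\kappa_i-\kappa_j=k_i-k_j$. Reorder the coordinates so that $j$ directly follows $i$. Let $P\subset\GL_n$ be the corresponding parabolic subgroup over $\Z_p$, with Levi factor $\GL_2\times\mathbb G_m^{n-2}$. The integral points $\kappa$ of $H$ index the homogeneous bundles $\cV_\kappa=\cV\otimes\cO(\chi)$ on $\GL_n/P$. Here $\cV$ is fixed of rank $k_i-k_j$, and $\chi\in\Z^{n-1}$ runs over the characters of $P$. Let $H^+$ be the set of these points which are strictly decreasing for the new order. For $\kappa\in H^+$ we have $H^0(\cV_\kappa)_E=V_\kappa$.

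Let $\cD$ be the sheaf of $E[H]$-algebras whose specialization at $\kappa$ is the sheaf of differential operators on $\cV_\kappa$. Let $X_\beta$ be the image of $U\otimes_\cZ E[\kappa]$ in $H^0(\cD)$. It is a Harish-Chandra bimodule, torsion free over $E[H]$, and it maps to $\End(V_\kappa)$ for $\kappa\in H^+$.

\begin{lemma}\label{density}
The map $X_\beta\otimes_UM^{\an}\ra\prod_{\kappa\in H^+}\End(V_\kappa)\otimes_UM^{\an}$ is injective.
\end{lemma}
\begin{proof}
The module $M^{\an}$ is finite free over $\fD$, and $B_m$ has an orthonormal basis. By (\ref{levels}), it suffices to show that $H^0(\cD)\otimes_U\widehat U_m\ra\prod_\kappa\End(V_\kappa)$ is injective.

Let $\cD_m$ be the integral form of $\cD$ which on each Weyl translate of the big cell, with coordinates $z$, is
\[
\End(V_0)\otimes\cO_E[z]\langle p^m\partial_z\rangle\otimes\cO_E[p^m\chi],
\]
where $V_0$ is the fibre of $\cV$. Filter it by the total degree in $\partial_z$ and $\chi$. The graded sheaf is $\mathcal End(\cV)$ tensored with the symmetric algebra of a vector bundle which is generated by $p^m\mathfrak{gl}_n(\cO_E)$. By properness, its global sections are finite over $\Sym(p^m\mathfrak{gl}_n(\cO_E))$. So $H^0(\cD_m)$ is finite over the enveloping algebra of $p^m\mathfrak{gl}_n(\cO_E)$. Its $p$-adic completion, with $p$ inverted, is therefore $H^0(\cD)\otimes_U\widehat U_m$.

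The sheaf $\cD_m/\varpi$ is locally free on an integral scheme. Hence $H^0(\cD_m)$ is saturated in the ring of sections over the big cell, and the map between their completions is injective. So an element of $H^0(\cD)\otimes_U\widehat U_m$ is determined by the operator
\[
\delta=\sum_\gamma a_\gamma\,(p^m\partial_z)^\gamma,\qquad a_\gamma\in\End(V_0)\otimes E\langle z,p^m\chi\rangle,\quad a_\gamma\ra0,
\]
which it defines. Suppose that $\delta$ kills every $V_\kappa\subset V_0\otimes E[z]$. A given $f\in V_0\otimes E[z]$ lies in $V_\kappa$ for all sufficiently dominant $\chi$, and these $\chi$ are dense in $\Z_p^{n-1}$. So the power series $\delta f$ is zero. This holds for all $f$, and induction on $\gamma$ gives $a_\gamma=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{fitting}]
Let $\widetilde\fX_p\ra\fX_p$ be the finite cover which orders the Sen weights as $\kappa_1,\dots,\kappa_n$. By (P3), $\cO(\widetilde\fX_p)$ acts on $X_\beta\otimes_UM^{\an}$. Fix $b>k_1-k_n$. Over an affinoid and for $m\gg0$, the module $D^+_{\dif,m}/t^b$ of the universal representation is a vector bundle with coefficients extended to $\Q_p(\mu_{p^m})$. Its formation commutes with base change and with increasing $m$ \cite{BC}. Consider the ideal of submaximal minors of $\nabla-\kappa_i$ on this bundle. It is $\Gamma$-stable, so it descends to a coherent ideal sheaf $\cI$ on $\widetilde\fX_p$.

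Take a de Rham point with weights $\kappa\in H^+$. There the kernel of $\nabla-\kappa_i$ has dimension $\#\{l\ |\ \kappa_l\leq\kappa_i<\kappa_l+b\}\geq2$. So $\cI$ vanishes at this point. By (P2), $H^0(\cI)$ kills $\End(V_\kappa)\otimes_UM^{\an}$, whose dual consists of locally algebraic vectors of type $V_\kappa^*$. By Lemmas~\ref{density} and \ref{exact}, it kills $X_\beta\otimes_UM$.

Next we show that $Q_\beta$ is a quotient of $X_\beta\otimes_{E[\kappa]}S$. The kernel $J$ of $U_S\ra X_\beta\otimes_{E[\kappa]}S$ contains $h_\beta$, and remains a proper ideal at the generic point of $S/h_\beta$. At that point $J\Delta_1$ is a proper submodule of the dominant Verma module \cite{BG}. This Verma module has length two, so $J\Delta_1$ lies in $\Delta_{s_\beta}$ there. Since $Q_\beta$ is torsion free over $S/h_\beta$, the ideal $J$ maps to zero in it.

Thus $H^0(\cI)$ kills $Q_\beta\otimes M$. As $\widetilde\fX_p$ is quasi-Stein, $H^0(\cI)$ generates $\cI R$. Over $R$, the generalized $k_i$-eigenspace of $\nabla$ in $D^+_{\dif,m}/t^b$ is $t^{k_i}F_i\otimes\Q_p(\mu_{p^m})$. The operator $\nabla-\kappa_i$ acts on it as $\nu-h_i$, and is invertible on the other generalized eigenspaces. So $\cI R$ is the ideal in the statement.
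\end{proof}

\begin{lemma}\label{small}
Every $X\in\cH$ with $\bV X=0$ has a finite filtration whose graded pieces are quotients of bimodules $V\otimes_EQ_\beta$.
\end{lemma}
\begin{proof}
As $X$ is Noetherian, it suffices to find a non-zero map $V\otimes Q_\beta\ra X$ when $X\neq0$. Let $\fq\subset S$ be an associated prime of $X$. We work in category $\cO$ over the residue field $k(\fq)$, where the integral roots are the $\beta$ with $h_\beta\in\fq$. Let $L$ be a simple submodule of $X[\fq]_\fq$. It is not antidominant, because $\Hom(\Theta,L)=0$ and every Verma module occurs in $\Theta$.

By \cite{BG}, the projective cover of $L$ is $F\Delta_1$ for a projective functor $F$, and $F$ commutes with the action of $W$ on the Grothendieck group. Suppose $FQ_\beta=0$ over $k(\fq)$ for all integral $\beta$. Then the class of $F\Delta_1$ is invariant under the integral Weyl group. So the antidominant Verma module occurs in $F\Delta_1$, and $L$ is antidominant by BGG reciprocity. This is a contradiction. Hence some $FQ_\beta$ is a non-zero quotient of $F\Delta_1$, and it surjects onto $L$. It remains to clear denominators.
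\end{proof}

From now on we put $N=\Theta\otimes M$. It is a module over $C_R=C\otimes_SR$, flat over $R$.

\begin{corollary}\label{codim2}
Let $\fp$ be a prime of $R$.

(1) If $\nu$ is a regular matrix over $k(\fp)$, then $\Ext^1_{C_R}(S_v\otimes_SR,N)_\fp=0$ for all $v$.

(2) Suppose $\fp\cap S=(h_\beta)$, and use the notation of (\ref{local2}). On the factor of $N_\fp$ which corresponds to $\{v,vs_\beta\}$, we have $N_\fp[\eta]=\xi N_\fp$ and $eN_\fp[\xi]\subset\eta N_\fp$.

(3) Every prime of height at most two satisfies the hypothesis of (1) or of (2).
\end{corollary}
\begin{proof}
(1) By Lemma~\ref{exact}, the module in question is the localization of $X\otimes M$, where $X=\Ext^1_C(S_v,\Theta)$. We have $\bV X=\Ext^1_C(S_v,C)=0$, as $C$ is a Frobenius $S$-algebra. The restriction of $\nu$ to each $F_i$ is regular at $\fp$. So one of the minors in Proposition~\ref{fitting} is a unit, and $(Q_\beta\otimes M)_\fp=0$ for all $\beta$. We conclude by Lemma~\ref{small}.

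(2) Localize $S$ at $(h_\beta)$, and let $P$ be the factor of $\Theta$ for $\{v,vs_\beta\}$. By (\ref{verma}), $P[\xi]\cong\Delta_v$ and $P[\eta]\cong\Delta_{vs_\beta}$. Both $P[\eta]/\xi P$ and $P[\xi]/\eta P$ are killed by $\bV$. The only simple quotient of $\Delta_{vs_\beta}$ is antidominant, so the first of these is zero. The second is killed by $h_\beta=\eta-\xi$. So it is a proper quotient of a Verma module of length two, hence zero or simple. By Lemma~\ref{small} it is a quotient of some $V\otimes Q_\beta$. The minors in Proposition~\ref{fitting} generate the ideal $(h_\beta,e)$ of $R_\fp$. Now tensor with $M$ and use Lemma~\ref{exact}.

(3) If $\fp\cap S$ has height two, then $\fp$ is extended from $E[[h]]$, by Lemma~\ref{smooth}. The entries of $\nu$ next to the diagonal are then non-zero in $k(\fp)$, so $\nu$ is regular. Otherwise either $\fp\cap S=(h_\beta)$ for some $\beta$, or the eigenvalues of $\nu$ are distinct in $k(\fp)$.
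\end{proof}

\subsection{Change of weights and of filtrations}
For $\cF\in\cS$ we set
\[
\Phi(\cF)=\{z\in H^0(\cF)\otimes_RN\ |\ (h'_i\otimes1)z=(1\otimes h'_i)z\text{ for all }i\}=\Hom_{C_R}(H^0(\cF)^\vee,N),
\]
where $(-)^\vee$ is the $R$-linear dual. This is an $R\otimes_ED(G)$-module. By (\ref{verma}) and Lemma~\ref{exact} we have $\Phi(\cO_v)\cong M_v$. By Proposition~\ref{std} (2) we have $\Phi(\cO_Y)\cong N$.

\begin{theorem}\label{phi}
The module $\Phi(\cF)$ is flat over $R$ for every $\cF\in\cS$, and $\Phi$ preserves short exact sequences with terms in $\cS$.
\end{theorem}
\begin{proof}
The functor $\Phi$ is left exact. By induction on the length of a filtration, it suffices to prove the following. Let $0\ra\cF'\ra\cF\ra\cO_{v'}\ra0$ be exact, with $\cF'\in\cS$ and $\Phi(\cF')$ flat. Then the cokernel $Q$ of $\Phi(\cF)\ra\Phi(\cO_{v'})$ is zero.

We first show that $Q_\fp=0$ if $\fp$ has height at most two. We have $Q\subset\Ext^1_{C_R}(H^0(\cF')^\vee,N)$, and $H^0(\cF')^\vee$ is filtered by modules $S_v\otimes_SR$. This settles case (1) of Corollary~\ref{codim2}. In case (2) we work on the scheme (\ref{local}), with $v'\in\{v,vs_\beta\}$. Both of its components are closed in $\bP^1_{R_\fp}$, so $H^1(\cF')=H^1(\cF'(-1))=0$ there.

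Suppose $v'=vs_\beta$. The restriction map $\cO\ra\cO_{vs_\beta}$ lifts to $\cF$. By (\ref{local2}), it induces on $\Phi$ the map $\xi:N_\fp\ra N_\fp[\eta]$. This map is surjective by Corollary~\ref{codim2} (2).

Suppose $v'=v$. The restriction map $\cO(1)\ra\cO_v$, which sends $u$ to $1$ and $w$ to $0$, lifts to $\cF$. By (\ref{local2}),
\[
\Phi(\cO(1))=\{u\otimes a+w\otimes a'\ |\ a,a'\in N_\fp,\ \xi a=0,\ ea=\eta a'\}.
\]
The induced map to $\Phi(\cO_v)_\fp=N_\fp[\xi]$ sends such an element to $a$. It is surjective because $eN_\fp[\xi]\subset\eta N_\fp$.

Now suppose $Q\neq0$, and localize at an associated prime $\fp$ of $Q$. It has height at least three, so flat modules have no local cohomology in degrees $\leq2$. The module $\Phi(\cF)$ is the kernel of a map of flat modules, so $H^1_\fp(\Phi(\cF))=0$. As $H^2_\fp(\Phi(\cF'))=0$, we get $H^1_\fp(\Phi(\cF)/\Phi(\cF'))=0$. The module $M_{v'}$ is flat by Proposition~\ref{flatv}. Hence $H^0_\fp(Q)=0$, a contradiction.
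\end{proof}

The sheaf $\cE_Y$ lies in $\cS$, and $\Phi(\cE_Y)$ is a left $A_R$-module. For a finitely generated right $A_R$-module $F$ we define
\[
\Psi(F)=F\otimes_{A_R}\Phi(\cE_Y).
\]

\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{std} (4), every $\cF\in\cS$ has a projective resolution with all terms and syzygies in $\cS$. By Proposition~\ref{std} (3) and Theorem~\ref{phi}, both $\Hom(\cE_Y,-)$ and $\Phi$ keep it exact. Hence
\begin{equation}\label{derived}
\Hom(\cE_Y,\cF)\otimes^L_{A_R}\Phi(\cE_Y)\cong\Phi(\cF).
\end{equation}
By Proposition~\ref{criterion}, $\Psi$ is exact on $\Mod(A_0)$.

The module $\Psi(A_0)=\Phi(\cE_Y)/\fm$ is a successive extension of the coadmissible modules $M_v/\fm$. An extension of coadmissible modules is coadmissible, since $D_r$ is flat over $D(K)$ and $\varprojlim_r$ is exact on coherent systems. So all the $\Psi(F)$ are coadmissible. They are therefore duals of admissible representations \cite[Thm.~6.3]{ST}. Taking $\cF=\cO_1$ in (\ref{derived}) and reducing modulo $\fm$ gives (1).

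(2) All the functors involved are right exact on $A_R$-modules. So it suffices to give natural isomorphisms on projective sheaves $\cP$. Write $B=E[h']$. Given two commuting actions of a ring, we denote their equalizer by a superscript. As $B$ is a Frobenius algebra over $B^{s_i}$, for any $B$-modules $X$ and $X'$ we have
\[
\big((B\otimes_{B^{s_i}}X)\otimes X'\big)^B\cong(X\otimes X')^{B^{s_i}}\cong\big(X\otimes(X'\otimes_{B^{s_i}}B)\big)^B.
\]
By (O3), $\Theta_iN\cong N\otimes_{B^{s_i}}B$. Here $D(G)$ acts on the first factor, and the action of $B$ induced by functoriality of $\Theta_i$ is on the second. Take $X=H^0(\cP)$ and $X'=N$, and use (\ref{VR}). We get $\Phi(\sR_i\cP)\cong\Theta_i\Phi(\cP)$. Similarly (O3) gives $TN\cong TM\otimes_{B^W}B$. The two actions of $B^W$ on $H^0(\cP)\otimes_RTM$ agree, as both factor through $R$. Hence $T\Phi(\cP)\cong H^0(\cP)\otimes_RTM$.

(3) A module in the block is a sum of finite dimensional $\fg$-modules exactly when all the $\Theta_i$ kill it. By adjunction, a module of the form $\Theta_iX$ has no non-zero quotient or submodule of this kind. Let $F'\subset F$ be the sum of the images of the counits $\sR_iF\ra F$ for $1\leq i<n$. By (2), $\Psi(F')$ has no non-zero $\fg$-finite quotient. The module $F/F'$ is killed by these $\sR_i$. By Lemma~\ref{climb} and the vanishing of $\Ext^1(L_0,L_0)$, it is isomorphic to $\Hom(F,L_0)^*\otimes L_0$. By (2) again, $\Psi(L_0)$ is $\fg$-finite. Hence
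\[
(\Psi(F)^*)^{\lalg}\cong\Hom(F,L_0)\otimes_E\Psi(L_0)^*.
\]
Take $F=Z_{\Fil}$, which has simple head. If $\pi(\rho)^{\lalg}\neq0$, we find that this head is $L_0$ and that $\Psi(L_0)^*\cong\pi(\rho)^{\lalg}$.

Finally, suppose $\Psi(L)=0$ for a simple module $L$. By (2) and exactness, $\Psi$ kills every constituent of every $\sR_{i_1}\cdots\sR_{i_m}L$ with $1\leq i_a<n$. By Lemma~\ref{climb} it kills $L_0$, a contradiction. So $\Psi$ is faithful.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
For (1), apply $\Psi$ to a composition series of $Z_y$.

For (2), let $P=\Hom(\cE_Y,\cO_Y)/\fm$, so that $\Psi(P)\cong\Theta\pi(\rho)^*$. By Proposition~\ref{std} (2) and (3), $Z_{\Fil}$ embeds in $P$. The group $\SL_n(E)$ acts compatibly on $A_0$ and on $P$, and transitively on $\cB(E)$. So every $Z_y$ embeds in $P$ and has head $L_0$. The $Z_y$ are pairwise non-isomorphic, because the skyscrapers are. So their images in $P$ are distinct, and they remain distinct under the exact faithful functor $\Psi$. The other assertions follow from Theorem~\ref{main}, since $H^0(Z_y)=E$ and $\sR_i\cO_y=\pi_i^*\cO_{\pi_i(y)}$.
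\end{proof}

\subsection{Some complements}\label{seccomp}
Assume $\pi(\rho)^{\lalg}\neq0$. The extensions of $L_0$ by the other simple modules stay non-split under $\Psi$.

\begin{proposition}
For every simple module $L\neq L_0$, the map
\[
\Ext^1_{A_0}(L_0,L)\ra\Ext^1_G(\pi_L,\pi(\rho)^{\lalg})
\]
induced by $\Psi$ is injective.
\end{proposition}
\begin{proof}
Let $F$ be a non-split extension of $L_0$ by $L$. Choose $1\leq i<n$ with $\sR_iL\neq0$. The unit $F\ra\sR_iF$ is non-zero on the socle $L$, hence injective. So $\Psi(F)$ embeds in $\Theta_i\Psi(F)$, which has no non-zero $\fg$-finite submodule. Thus $\Psi(L_0)$ does not split off from $\Psi(F)$.
\end{proof}

\begin{remark}
For $1\leq j<n$, let $\omega_j$ and $\alpha_j$ be the $j$-th fundamental weight and simple root. Let $L_j$ correspond to the restricted weight $\ell\omega_j-\alpha_j$. The $\SL_n$-modules $L(\ell\omega_j)$ and $L(\ell\omega_j-\alpha_j)$ lie in adjacent alcoves, so they have a non-split extension \cite[II.7]{Ja}. Hence, in characteristic $\ell$, the space $\Ext^1(L_0,L_j)$ contains the Frobenius twist of the $j$-th fundamental representation. By the proposition,
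\[
\dim_E\Ext^1_G(\pi_{L_j},\pi(\rho)^{\lalg})\geq\binom nj.
\]
Breuil \cite{Br} conjectured that for each $j$ there is a representation whose extension group with $\pi(\rho)^{\lalg}$ is an exterior power of $D_{\dR}(\rho)$ of this dimension. The subquotients $\pi_{L_j}$ of $\pi(\rho)$ are candidates for these representations, for every simple root and every inertial type. We do not prove the opposite inequality.
\end{remark}

\end{document}
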